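\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheoremstyle{citing}{3pt}{3pt}{\itshape}{}{\bfseries}{.}{.5em}{\thmnote{#3}}
\theoremstyle{citing}
\newtheorem*{citing}{}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{miniremark}[theorem]{}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Sph}{\mathbf{S}^2}
\newcommand{\B}{\mathbf{B}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\Per}{\mathbf{P}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\restrict}{\mathop{\llcorner}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
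\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{Sharp lower bounds on the total mean curvature of surfaces and integral
varifolds in three dimensional space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The integral of the modulus of the mean curvature of a closed connected surface
immersed in $\R^3$ is shown to be at least the total mean curvature of its
convex hull. A sharp remainder term controls any area in excess of that of the
hull. This proves Topping's conjecture on the diameter. It also proves
Minkowski's inequality between total mean curvature and area without convexity,
in particular for every mean convex domain in $\R^3$.

The results hold for integral varifolds with square integrable mean curvature.
The proof touches the support from outside by an outward minimising set whose
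plane sections have no holes, and applies the Lusin property of the generalised
Gauss map on the contact set.
\end{abstract}

\section*{Introduction}

\subsubsection*{Overview}
In \cite{Men23}, Menne obtained the sharp lower bound on $\int |H|^m$ for $m$
dimensional integral varifolds in $\R^{m+1}$. The support is touched from
outside by hyperplanes, and curvature is counted on the contact set only. The
crux is a Lusin property of the Gauss map: no curvature is lost on a set of
measure zero.

The present paper carries this idea over to $\int |H|$ for surfaces in $\R^3$.
This integral is not scale invariant, and it is to be compared with the diameter
and with the area. Hyperplanes are replaced by a hull which is a minimal surface
away from the contact set. Its total mean curvature is then paid for by the
given surface. The hull can be chosen so that its plane sections have no holes,
and Crofton's formula then bounds its total mean curvature from below.

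\subsection*{Description of results}
Mean curvature is the sum of the principal curvatures, so the unit sphere has
$|H|=2$. Further notation is collected in Section~\ref{sec:notation}.

\begin{citing}[General hypothesis]
Suppose $V$ is a nonzero two dimensional integral varifold in $\R^3$,
$S=\spt\|V\|$ is compact, $\h$ is square integrable with respect to $\|V\|$, and
$\delta V(g)=-\int \h\bullet g\ud\|V\|$ for every smooth vector field $g$. Let
\[
 A(V)=\|V\|(\R^3),\qquad M(V)=\textstyle\int|\h|\ud\|V\|.
\]
\end{citing}

A closed immersed surface $\Sigma$ of class $C^{1,1}$, orientable or not, induces
such a varifold with the same area and with $M(V)\leq\int_\Sigma|H|$. Surfaces
with triple junctions, such as double bubbles, are covered as well.

For a compact convex set $K$, denote its surface area by $A(K)$, its
circumradius by $R(K)$, and $4\pi$ times its mean width by $M(K)$. If $\partial
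K$ is a smooth surface, then $M(K)=\int_{\partial K}H$.

\begin{citing}[Comparison with the convex hull, see \ref{thm:main}]
Suppose $V$ satisfies the general hypothesis, $S$ is connected, and $K$ is the
convex hull of $S$.

Then
\[
 M(V)\geq M(K)+2R(K)^{-1}\max\{0,A(V)-A(K)\}.
\]
\end{citing}

Equality holds for smooth convex surfaces and for round spheres of any integer
multiplicity.

\subsubsection*{Diameter}
Topping proved that the diameter of a closed connected surface is bounded by a
multiple of $\int|H|$, see \cite{Top98,Top08}; Simon \cite{Sim93} had given a
related estimate. Topping conjectured that, for the extrinsic diameter in
$\R^3$, long thin cylinders give the best constant. Miura \cite{Miu21} confirmed
this for simply connected surfaces of revolution. Bounds for varifolds, with
constants that are not sharp, are due to Menne and Scharrer \cite{MS}.

\begin{citing}[Topping's conjecture, see \ref{cor:topping}]
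If $V$ satisfies the general hypothesis and $S$ is connected, then
$M(V)>2\pi\diam S$. The constant is optimal.
\end{citing}

Consequently, the diameter of a compact connected minimal surface in $\R^3$ is
less than half the length of its boundary, however many components the boundary
has, see \ref{cor:boundary}. Miura \cite{Miu22} had observed that the conjecture
would give the optimal bound here.

\subsubsection*{Area}
Minkowski \cite{Min} proved $M(K)^2\geq16\pi A(K)$ for convex bodies. The
inequality was extended to star-shaped mean convex domains by Guan and Li
\cite{GL}, and to outward minimising domains by Huisken, see \cite{FS}. For a
general smooth domain, Agostiniani, Fogagnolo and Mazzieri \cite{AFM} proved it
with the area of the outward minimising hull in place of the area of the
surface. The former may be much smaller.

Whether mean convexity alone suffices, and whether spheres minimise $\int|H|$ at
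given area, are the questions studied by Dalphin, Henrot, Masnou and Takahashi
\cite{DHMT}, who obtained results for surfaces of revolution. The modulus cannot
be omitted, even near the sphere, see \cite{DHMT,Gla,CEK}. For general surfaces,
Brendle's inequality \cite{Bre} yields the constant $4\pi$ in place of $16\pi$;
see \cite{San,Tsi} for varifold versions of it.

\begin{citing}[Minkowski's inequality, see \ref{cor:minkowski}]
If $V$ satisfies the general hypothesis, then $M(V)^2\geq16\pi A(V)$. Equality
holds precisely for round spheres of multiplicity one. If $S$ is connected and
$K$ is its convex hull, then
\[
 M(V)^2-16\pi A(V)\geq M(K)^2-16\pi A(K)+(M(V)-M(K))^2.
\]
\end{citing}

Both questions are thereby answered affirmatively in $\R^3$. The proof does not
use inverse mean curvature flow.

\subsection*{Possible lines of further study}
\paragraph{Higher dimensions.} Only surfaces in $\R^3$ are treated here. The
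argument uses that planes are both minimal hypersurfaces and the sections
occurring in Crofton's formula for $\int H$. Minkowski's inequality for mean
convex domains in $\R^n$ with $n\geq4$ is not decided by it.

\paragraph{Geodesic diameter.} It would be interesting to know whether the
constant $2\pi$ persists for the intrinsic diameter, or in higher codimension.

\subsection*{Organisation of the paper}
Section~\ref{sec:notation} states the results quoted from the literature. The
hull is constructed in Sections \ref{sec:outward} and \ref{sec:hull}, and its
contact set is analysed in Section~\ref{sec:contact}. After two facts from
integral geometry in Section~\ref{sec:crofton}, the inequalities are derived in
Section~\ref{sec:main}.

\section{Notation and quoted results}\label{sec:notation}
Open and closed balls are denoted by $\U(a,r)$ and $\B(a,r)$, and perimeter by
$\Per$. For $C\subset\R^3$, let $C_r=C+\B(0,r)$. For a nonempty compact convex
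set $K$,
\[
 M(K)=\int_{\Sph}\Big(\sup_{z\in K}z\bullet e-\inf_{z\in K}z\bullet e\Big)\ud\HH^2e,
 \qquad A(K)=\lim_{r\to0+}\Per(K_r).
\]

\begin{miniremark}\label{mr:regular}
A nonempty compact set $F\subset\R^3$ is called \emph{regular} if, near each
boundary point and after a rotation, it is the subgraph of a function which
belongs to $W^{2,q}$ for all $q<\infty$.

Its outer unit normal $\nu$ is then H\"older continuous with every exponent less
than one. At $\HH^2$ almost all points, $\partial F$ has a second order Taylor
expansion and $\nu$ is differentiable. The eigenvalues $k_1\leq k_2$ of $D\nu$
are the principal curvatures, and $H=k_1+k_2$. The area formula holds for maps of
class $W^{1,q}$ on $\partial F$ with $q>2$. The first variation formula gives
\[
 2\Per(F)=\int_{\partial F}H(p)\,p\bullet\nu(p)\ud\HH^2p.
\]
\end{miniremark}

\begin{miniremark}\label{mr:varifold}
Suppose $V$ satisfies the general hypothesis. The following three facts will be
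used.
\begin{enumerate}
\item\label{it:density} One has $\|V\|=\Theta\,\HH^2\restrict S$ with
$\Theta\geq1$, and $S$ has finitely many connected components; see
\cite[Appendix~A]{KS} and \cite[\S\,5]{Men23}.
\item\label{it:c2} Countably many surfaces $N_i$ of class $C^2$ cover $\|V\|$
almost all of $S$, and $\h$ equals the mean curvature vector of $N_i$ at $\|V\|$
almost all points of $N_i$; see \cite[4.8]{Men13}.
\item\label{it:lusin} (Lusin property.) Suppose $X\subset S$ and $\|V\|(X)=0$.
Then the set of $u\in\Sph$ such that $S\cap\U(a+ru,r)=\varnothing$ for some
$a\in X$ and some $r>0$ has $\HH^2$ measure zero; see \cite[\S\S\,21--23]{Men23}.
\end{enumerate}
\end{miniremark}

\begin{miniremark}\label{mr:minimal}
Three regularity results are also needed.
\begin{enumerate}
\item\label{it:almostmin} Suppose $E\subset\R^3$ is bounded with positive volume,
$\Lambda<\infty$, and
$\Per(E)\leq\Per(G)+\Lambda\LL^3(E\triangle G)$ for all bounded measurable $G$.
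Then $E$ is almost equal to a regular set. Indeed, its boundary is of class
$C^{1,\alpha}$ by \cite[21.8, 28.1]{Mag} and has mean curvature bounded by
$\Lambda$, so that the elliptic $L^q$ theory applies.
\item\label{it:allard} There exist $\eta,\gamma>0$ with the following property.
Suppose $F$ is regular, $0\in\partial F$, $|H|\leq\eta/r$ almost everywhere, and
$\HH^2(\partial F\cap\U(0,r))\leq(1+\eta)\pi r^2$. Then $\nu(p)\bullet\nu(q)>0$
for $p,q\in\partial F\cap\B(0,\gamma r)$. This is a weak form of Allard's
theorem, see \cite[\S\,8]{All} or \cite[24.2]{Sim83}.
\item\label{it:schoen} The principal curvatures of a two-sided stable minimal
surface properly embedded in $\U(a,r)\subset\R^3$ are bounded on $\B(a,r/2)$ by a
universal multiple of $1/r$; see Schoen \cite{Sch}.
\end{enumerate}
\end{miniremark}

\section{Outward minimising sets}\label{sec:outward}
The aim of this section is Theorem~\ref{thm:deep}. It says that, for the sets
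occurring later, a hole in a plane section reaches a definite distance from the
set.

\begin{definition}
A regular set $F$ is \emph{outward minimising} if $\Per(F)\leq\Per(G)$ for every
bounded measurable $G\supset F$.

For $\eps>0$, let $\mathscr F(\eps)$ be the class of outward minimising regular
sets $F$ which admit a closed set $Z\subset\partial F$ with two properties:
$\partial F\setminus Z$ is a smooth minimal surface, and each point of $Z$
belongs to a closed ball of radius $\eps$ contained in $F$.
\end{definition}

\begin{remark}\label{rem:outward}
If $F$ is outward minimising, outward variations show that $H\geq0$ almost
everywhere. If $U$ is bounded, open and convex, comparison with $F\cup U$ gives
\[
 \HH^2(U\cap\partial F)\leq\HH^2(\partial U\setminus\Int F).
\]
If $F\in\mathscr F(\eps)$, then $H\leq2/\eps$ almost everywhere. Moreover,
$\partial F\setminus Z$ is stable, because the second variation is nonnegative on
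nonnegative functions and takes the same value on $\phi$ and $|\phi|$.
\end{remark}

\begin{lemma}\label{lem:halfspace}
Suppose $F$ is an outward minimising regular set and $W$ is an open half-space.

Then every connected component of $W\setminus F$ is unbounded.
\end{lemma}

\begin{proof}
Assume $W=\{z:z_3>0\}$ and that $U$ is a bounded component. Since $\partial
U\subset\partial F\cup\partial W$, the set $U$ has finite perimeter. Let
$T=W\cap\partial U\subset\partial F$, and let $b$ be the area of the part of the
reduced boundary of $U$ in $\partial W$. The points of $T$ are interior to $F\cup
U$, hence
\[
 \Per(F\cup U)\leq\Per(F)-\HH^2(T)+b.
\]
The divergence theorem on $U$ yields
\[
 b=-\int_T\nu_3\ud\HH^2,\qquad 0<\LL^3(U)=-\int_Tz_1\nu_1\ud\HH^2z.
\]
By the second equation, $\nu$ is not almost everywhere vertical on $T$. Therefore
$b<\HH^2(T)$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:nearest}
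Suppose $\eps>0$.

Then there exists $c>0$ with the following property. If $F\in\mathscr F(\eps)$,
$0<\dist(x,F)\leq c$, and $p,q$ are points of $F$ nearest to $x$, then
$(x-p)\bullet(x-q)>0$.
\end{lemma}

\begin{proof}
Otherwise there are $F_j$, $Z_j$, $x_j$, $p_j$, $q_j$ violating the conclusion
with $d_j=\dist(x_j,F_j)\to0$. The outer normals of $F_j$ at $p_j$ and $q_j$
point towards $x_j$, so
\begin{equation}\label{eq:normals}
 \nu(p_j)\bullet\nu(q_j)\leq0.
\end{equation}
Let $\varrho_j=\dist(p_j,Z_j)$. After passing to a subsequence, one of two cases
occurs.

\emph{First case: $\varrho_j\to0$.} Choose $z_j\in Z_j$ nearest to $p_j$. Move
$z_j$ to the origin, rotate so that $\nu(z_j)=e_3$, and dilate by
$(\varrho_j+2d_j)^{-1}$. Keep the notation for the transformed objects. Then
$p_j,q_j\in\B(0,1)$, the mean curvature of $\partial F_j$ tends to zero
uniformly, and each compact subset of $\{z:z_3<0\}$ eventually lies in $\Int
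F_j$.

By \ref{rem:outward}, a subsequence of the varifolds associated with $\partial
F_j$ converges to a stationary varifold $Y$. It is supported in $\{z:z_3\geq0\}$
and satisfies $\|Y\|(\U(0,r))\leq4\pi r^2$ for all $r$. Testing $\delta Y=0$ with
$\phi^2(1+z_3)^{-1}e_3$ and using Cauchy's inequality, one obtains
\[
 \int\phi^2(1+z_3)^{-2}|T_\natural e_3|^2\ud Y(z,T)\leq4\int|D\phi|^2\ud\|Y\|,
\]
where $T_\natural$ is the orthogonal projection onto $T$. Take $\phi$ equal to
$1$ on $\B(0,t)$, to $0$ outside $\B(0,t^2)$, and to $2-\log|z|/\log t$ in
between. The right hand side tends to zero as $t\to\infty$, so $Y$ almost all
planes are horizontal. Stationarity now shows that $\|Y\|$ is invariant under
horizontal translations. Thus $\|Y\|=\LL^2\times\beta$ for a measure $\beta$ on
$[0,\infty)$.

Apply \ref{rem:outward} to the cylinder $\{z:z_1^2+z_2^2<r^2,\ -1<z_3<s\}$, whose
bottom eventually lies in $\Int F_j$. In the limit,
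\[
 \pi r^2\beta([0,s))\leq\pi r^2+2\pi r(s+1).
\]
Letting $r\to\infty$ and then $s\to\infty$, one finds that $\beta$ has mass at
most one. Hence
\[
 \limsup_{j\to\infty}\HH^2(\partial F_j\cap\B(0,r))\leq\pi r^2
 \quad\text{for every $r>0$}.
\]
For large $j$, \ref{mr:minimal}\,(\ref{it:allard}) with $r=1/\gamma$ contradicts
\eqref{eq:normals}.

\emph{Second case: $\inf_j\varrho_j>0$.} Move $x_j$ to the origin and dilate by
$1/d_j$. By \ref{rem:outward} and \ref{mr:minimal}\,(\ref{it:schoen}), the
principal curvatures of $\partial F_j$ tend to zero locally uniformly. One may
assume $p_j\to p$ and $q_j\to q$ in $\Sph$, with $p\bullet q\leq0$. The sheets of
$\partial F_j$ through $p_j$ and $q_j$ converge locally in $C^1$ to the tangent
planes of $\Sph$ at $p$ and $q$. These planes cannot cross, because $\partial
F_j$ is embedded. Therefore $q=-p$, say $p=-e_3$.

For large $j$, the two sheets contain graphs over the horizontal disc of radius
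$10$, at vertical distance at most $3$ from each other. The set $F_j$ is adjacent
to the lower graph from below and to the upper graph from above. Adding the
region between the graphs to $F_j$ removes boundary of area at least $200\pi$ and
adds at most $60\pi$. This is a contradiction.
\end{proof}

\begin{theorem}\label{thm:deep}
Suppose $\eps>0$, $c$ is as in \ref{lem:nearest}, $F\in\mathscr F(\eps)$, and $D$
is the compact region bounded in a plane by a smooth Jordan curve $\Gamma\subset
F$.

Then either $D\subset F$, or some $x\in D$ satisfies $\dist(x,F)\geq c$.
\end{theorem}

\begin{proof}
Suppose $y\in D\setminus F$, and choose a ball containing $F\cup D$. By
\ref{lem:halfspace}, on each side of the plane there is a path in $\R^3\setminus
F$ which leaves $y$ perpendicularly, does not return to the plane, and ends
outside the ball. Join the two ends outside the ball. The resulting closed curve
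$\sigma$ in $\R^3\setminus F$ crosses $D$ exactly once, so its linking number
with $\Gamma$ is $\pm1$.

Let $d=\dist(\cdot,F)$. If $0<d(x)\leq c$ and $p$ is a point of $F$ nearest to
$x$, then \ref{lem:nearest} and compactness give
\[
 (x-p)\bullet(x'-q)>0
\]
whenever $x'$ is sufficiently close to $x$ and $q$ is a point of $F$ nearest to
$x'$. A partition of unity therefore produces a bounded smooth vector field $v$
on $\R^3\setminus F$ such that
\[
 \min\{v(x)\bullet(x-q):q\in F,\ |x-q|=d(x)\}
\]
is nonnegative for all $x$ and positive if $d(x)\leq c$. This minimum is lower
semicontinuous, and it equals $d(x)$ times the right derivative of $d$ along the
flow of $v$. Hence $d$ does not decrease along the flow, and it increases at a
uniform rate on each set $\{x:c'\leq d(x)\leq c\}$ with $c'>0$.

In finite time the flow moves $\sigma$, within $\R^3\setminus F$, into
$\{x:d(x)\geq c\}$. The resulting curve still links $\Gamma$, so it meets $D$.
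\end{proof}

\begin{remark}
The deformation in this proof is the one of Grove and Shiohama \cite{GS} for
distance functions without critical points.
\end{remark}

\section{A hull whose plane sections have no holes}\label{sec:hull}
The hull is obtained in \ref{thm:hull} by alternating two operations: minimising
perimeter subject to an obstacle, and closing a hole by a flat lid. Neither
operation creates mean curvature away from the original obstacle.

\begin{lemma}\label{lem:obstacle}
Suppose $B$ is compact and convex, and $O\subset B$ is a finite union of sets
$C_r$ with $C$ nonempty and compact and $r>0$. Call $F$ an \emph{envelope} of $O$
if $F$ is regular, $O\subset F\subset B$, and $F$ has least perimeter among all
bounded measurable sets containing $O$.

Then the following three statements hold.
\begin{enumerate}
\item There exists an envelope of $O$.
\item Every envelope $F$ of $O$ is outward minimising, and $H=0$ almost
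everywhere on $\partial F\setminus O$.
\item If $F$ is an envelope of $O$, and $O'$ is a set of the same type with
$O\subset O'\subset B$, then some envelope of $O'$ contains $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Intersection with $B$ does not increase perimeter. Hence compactness provides a
set $E$ with $O\subset E\subset B$ which has least perimeter among all bounded
sets containing $O$.

Let $G$ be a bounded set of finite perimeter. The divergence theorem for
$(z-a)/r$ on $\U(a,r)\setminus G$ gives
\[
 \Per(G\cup\U(a,r))\leq\Per(G)+3r^{-1}\LL^3(\U(a,r)\setminus G).
\]
Up to a null set, $O$ is a countable union of open balls whose radii are at least
some $r_0>0$. Add these balls one at a time and use lower semicontinuity. This
yields
\[
 \Per(E)\leq\Per(G\cup O)\leq\Per(G)+3r_0^{-1}\LL^3(E\setminus G).
\]
By \ref{mr:minimal}\,(\ref{it:almostmin}), every such minimiser $E$ is almost
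equal to an envelope. This proves the first statement, and the second is
immediate from minimality.

For the third, let $F'$ be an envelope of $O'$. Since $O\subset F\cap F'$,
\[
 \Per(F\cup F')\leq\Per(F)+\Per(F')-\Per(F\cap F')\leq\Per(F').
\]
Thus $F\cup F'$ is also a minimiser for $O'$, and its regular representative
contains $F$.
\end{proof}

\begin{theorem}\label{thm:hull}
Suppose $S\subset\R^3$ is nonempty and compact, $K$ is its convex hull, and
$\eps>0$.

Then there exists an outward minimising regular set $F$ with the following
properties.
\begin{enumerate}
\item\label{it:between} $S_\eps\subset F\subset K_\eps$.
\item\label{it:free} $H=0$ almost everywhere on $\partial F\setminus S_\eps$.
\item\label{it:noholes} If $\Pi$ is a plane transversal to $\partial F$, then
$\Pi\setminus F$ has no bounded component.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $B=K_\eps$ in \ref{lem:obstacle}. Let $O^0=S_\eps$, and let $F^0$ be an
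envelope of $O^0$. One constructs inductively obstacles $O^j$ and increasing
envelopes $F^j$ of $O^j$ which satisfy (\ref{it:between}) and (\ref{it:free}).
By (\ref{it:free}) and elliptic regularity, each $F^j$ belongs to $\mathscr
F(\eps)$, with $Z=S_\eps\cap\partial F^j$.

Stop if $F^{j-1}$ satisfies (\ref{it:noholes}). Otherwise, $\Pi\setminus F^{j-1}$
has a bounded component for some transversal plane $\Pi$. Push the outer boundary
curve of that component slightly into $\Int F^{j-1}$. This gives a smooth Jordan
curve $\Gamma^j\subset\Pi\cap\Int F^{j-1}$ which bounds a compact region
$D^j\subset\Pi$ not contained in $F^{j-1}$. Choose $r_j>0$ with
$(\Gamma^j)_{r_j}\subset\Int F^{j-1}$, and let
\[
 O^j=O^{j-1}\cup(D^j)_{r_j}.
\]
Since $(D^j)_{r_j}$ lies in the convex hull of $(\Gamma^j)_{r_j}$, one has
$O^j\subset B$. Let $F^j$ be an envelope of $O^j$ containing $F^{j-1}$.

To verify (\ref{it:free}) for $F^j$, consider $1\leq i\leq j$ and $p\in\partial
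F^j\cap(D^i)_{r_i}$. Then $\dist(p,D^i)=r_i$. The point of $D^i$ nearest to $p$
is not on $\Gamma^i$, because $(\Gamma^i)_{r_i}\subset\Int F^j$. Hence $p$ lies
in one of the two planes parallel to $D^i$ at distance $r_i$. The second
fundamental form of $\partial F^j$ vanishes almost everywhere on its intersection
with a plane. Together with \ref{lem:obstacle}, this proves (\ref{it:free}).

By \ref{thm:deep}, each step provides $x_j\in D^j\subset F^j$ with
$\dist(x_j,F^{j-1})\geq c$, where $c$ depends only on $\eps$. The points $x_j$
lie in $B$ and have mutual distances at least $c$. The construction therefore
stops after finitely many steps.
\end{proof}

\begin{remark}
The set $F^0$ is essentially the minimising hull of Huisken and Ilmanen
\cite{HI}. It does not suffice here, as a thin torus shows. The set $F$ is closer
to Spadaro's mean-convex hull \cite{Spa}, the least set containing a given set
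and all compact minimal surfaces with boundary in it. Spadaro studies that hull
by a curvature flow with obstacle. Only flat lids are needed here, and his
results are not used.
\end{remark}

\section{The contact set}\label{sec:contact}
In this section the mean curvature of the hull is identified, up to an error of
order $\eps$, with a part of the mean curvature of the varifold, see
\ref{thm:contact}. The Lusin property enters in \ref{lem:lusin}. It excludes that
the hull gains curvature by bending around a null subset of $S$.

\begin{miniremark}\label{mr:contact}
Suppose $V$ satisfies the general hypothesis, $\eps>0$, $F$ is a regular set
containing $S_\eps$, and $Z=S_\eps\cap\partial F$. Define
\[
 a(p)=p-\eps\nu(p)\quad\text{for $p\in\partial F$}.
\]
If $p\in Z$, then $\dist(p,S)=\eps$. The closed ball of radius $\eps$ about a
point of $S$ nearest to $p$ lies in $F$, so that point equals $a(p)$. Therefore
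\[
 a(p)\in S,\qquad S\cap\U(p,\eps)=\varnothing\qquad\text{for $p\in Z$},
\]
and $k_2\leq1/\eps$ almost everywhere on $Z$. The map $Da(p)$ is an endomorphism
of the tangent plane of $\partial F$ with eigenvalues $1-\eps k_i$. Its Jacobian
on $Z$ is $J=(1-\eps k_1)(1-\eps k_2)$.
\end{miniremark}

\begin{lemma}\label{lem:lusin}
Suppose $V$, $\eps$, $F$ and $Z$ are as in \ref{mr:contact}.

Then $k_2<1/\eps$ at $\HH^2$ almost all points of $Z$.
\end{lemma}

\begin{proof}
Let $Y$ be the set of points of $Z$ at which $k_2=1/\eps$. The area formula shows
$\HH^2(a[Y])=0$.

Suppose $\dist(b,F)>\eps$, and consider the inversion $\iota(z)=(z-b)/|z-b|^2$,
whose conformal factor is $\lambda(z)=|z-b|^{-2}$. For a smooth vector field $g$
with compact support away from $b$, one computes
\begin{align*}
 \delta(\iota_\#V)(\iota_*g)
 &=\int\lambda^2\big(\Div_Tg+2g\bullet\nabla\log\lambda\big)\ud V(z,T)\\
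 &=\int\lambda^2g\bullet\big(-\h+2T_\natural^\perp\nabla\log\lambda\big)\ud V(z,T).
\end{align*}
Hence $\iota_\#V$ satisfies the general hypothesis.

Let $Q(p)$ be the reflection in the plane orthogonal to $a(p)-b$, and put
$\nu_b(p)=Q(p)\nu(p)$. For $p\in Z$, the set $\iota[\U(p,\eps)]$ is an open ball
which does not meet $\iota[S]$. It has $\iota(a(p))$ on its boundary, with inner
normal $\nu_b(p)$. Applying \ref{mr:varifold}\,(\ref{it:lusin}) to $\iota_\#V$
and the null set $\iota[a[Y]]$, one obtains $\HH^2(\nu_b[Y])=0$. Thus the
Jacobian of $\nu_b$ vanishes almost everywhere on $Y$.

Since the image of $Da$ is orthogonal to $\nu$, differentiation gives
\[
 D\nu_b=Q\circ(D\nu-t_b\,Da),\qquad t_b=2\nu\bullet(a-b)/|a-b|^2.
\]
On $Y$, the Jacobian of $\nu_b$ therefore equals $\eps^{-1}|k_1-t_b(1-\eps
k_1)|$.

Suppose $\HH^2(Y)>0$. Then there is a point of $Y$ at which $k_1=t_b(1-\eps k_1)$
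for a countable dense set of admissible $b$, hence for all admissible $b$. This
forces $k_1\neq1/\eps$ and makes $t_b$ independent of $b$. But $t_b$ takes both
signs.
\end{proof}

\begin{remark}
If $V$ is induced by a closed immersed surface of class $C^2$ and $\eps$ is
small, the lemma is elementary. Indeed, $Z$ then lies in the immersed parallel
surface at distance $\eps$, whose principal curvatures have the form
$\kappa/(1+\eps\kappa)<1/\eps$. For varifolds with bounded mean curvature, Lusin
properties of the normal bundle were studied by Santilli \cite{San20}.
\end{remark}

\begin{theorem}\label{thm:contact}
Suppose $V$, $\eps$, $F$, $Z$ and $a$ are as in \ref{mr:contact}, $H\geq0$ almost
everywhere on $Z$, $S\subset\B(0,R)$, and $E=\int|\h|^2\ud\|V\|$.

Then there exists a $\|V\|$ measurable function $\theta:S\to[0,1]$ such that
\begin{gather*}
 \Big|\int_ZH\ud\HH^2-\int\theta|\h|\ud\|V\|\Big|\leq\eps E,\\
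 \Big|\int_ZH\,a\bullet\nu\ud\HH^2+\int\theta(z)\,\h(z)\bullet z\ud\|V\|z\Big|
 \leq\eps RE.
\end{gather*}
\end{theorem}

\begin{proof}
By \ref{lem:lusin}, $J>0$ almost everywhere on $Z$. Hence preimages of $\HH^2$
null sets under $a|Z$ are null.

By \ref{mr:varifold}\,(\ref{it:density})\,(\ref{it:c2}), $\HH^2$ almost all of
$S$ is covered by disjoint Borel sets $X_i\subset N_i$ on which $\h$ is the mean
curvature vector of $N_i$. One may assume that $N_i$ has a unit normal field
$n_i$. At almost all points $p$ of $Z\cap a^{-1}[X_i]$, the image of $Da(p)$ is
the tangent plane of $N_i$ at $a(p)$. Consequently, $\nu(p)=\pm n_i(a(p))$.

Differentiate this identity at density points of the sets on which the sign is
constant. It follows that the principal curvatures of $N_i$ at $a(p)$ with
respect to $\nu(p)$ are $\kappa_l=k_l/(1-\eps k_l)$ for $l=1,2$. With
$\eta=\kappa_1+\kappa_2$, one obtains
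\[
 \h\circ a=-\eta\,\nu,\qquad
 0\leq H/J=\eta+2\eps\kappa_1\kappa_2\leq\eta^++\eps|\h\circ a|^2/2
\]
almost everywhere on $Z$. Discard a null subset of $Z$ so that all these
relations hold everywhere. Then each $z\in S$ has at most two preimages, namely
$z\pm\eps n_i(z)$, and $\eta$ is positive at no more than one of them.

Write $H/J=\omega_1+\omega_2$ with $\omega_1=\min\{H/J,\eta^+\}$. Summing over
the preimages of $z$, one finds $\theta_0(z)\in[0,1]$ such that
\[
 \sum\omega_1=\theta_0(z)|\h(z)|,\qquad
 \sum\omega_1\nu=-\theta_0(z)\h(z),\qquad
 0\leq\sum\omega_2\leq\eps|\h(z)|^2.
\]
The conclusion follows from the area formula for $a$, with
$\theta=\theta_0/\Theta$, since $\Theta\geq1$ and $|a|\leq R$ on $Z$.
\end{proof}

\section{Two facts from integral geometry}\label{sec:crofton}
Both lemmas of this section are known. Proofs are included, in the first case
because the boundary is not of class $C^2$.

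\begin{lemma}\label{lem:crofton}
Suppose $F$ is a regular set, $\Pi(e,t)=\{z:z\bullet e=t\}$, and $\chi$ denotes
the Euler characteristic.

Then $\Pi(e,t)$ is transversal to $\partial F$ for almost all
$(e,t)\in\Sph\times\R$, and
\[
 \int_{\partial F}H\ud\HH^2
 =\int_{\Sph}\int_{\R}\chi(F\cap\Pi(e,t))\ud\LL^1t\ud\HH^2e.
\]
\end{lemma}

\begin{proof}
The tangent planes correspond to the images of $\partial F$ under the maps
$p\mapsto\pm(\nu(p),p\bullet\nu(p))$. These maps are H\"older continuous with an
exponent greater than $2/3$, so their images are $\HH^3$ null.

Fix $e$ such that almost all planes $\Pi(e,t)$ are transversal and $\nu\neq\pm e$
almost everywhere; almost all $e$ have these properties. Let
$\tau=e\times\nu/|e\times\nu|$. Near a point where $\nu\neq\pm e$, the surface
$\partial F$ is a graph over a plane containing $e$. By Fubini's theorem, for
almost all $t$, the section $F\cap\Pi(e,t)$ is therefore bounded by finitely many
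closed curves of class $W^{2,1}$ with curvature
$D\nu(\tau)\bullet\tau/|e\times\nu|$. The theorem of turning tangents and the
coarea formula give
\[
 2\pi\int_{\R}\chi(F\cap\Pi(e,t))\ud\LL^1t
 =\int_{\partial F}D\nu(\tau)\bullet\tau\ud\HH^2.
\]
As $e$ ranges over $\Sph$, the vector $\tau(p)$ is uniformly distributed on the
unit circle of the tangent plane at $p$. The integral of
$D\nu(\tau)\bullet\tau$ with respect to $e$ is thus $2\pi H$.
\end{proof}

\begin{lemma}\label{lem:linhart}
Suppose $K\subset\R^3$ is nonempty, compact and convex.

Then $4\pi R(K)\leq M(K)$.
\end{lemma}

\begin{proof}
Assume $R(K)=1$ and $K\subset\B(0,1)$. The origin is then a convex combination of
finitely many distinct points $z_i\in K\cap\Sph$. The sets
\[
 C_i=\Sph\cap\{e:z_i\bullet e\geq z_j\bullet e\text{ for all }j\}
\]
cover $\Sph$ and overlap in null sets. Each $C_i$ is spherically convex, contains
$z_i$, and lies in the closed hemisphere centred at $z_i$. It therefore meets
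each meridian issuing from $z_i$ in an initial arc of some length $t\leq\pi/2$.
Since $2\int_0^t\cos s\sin s\ud s\geq\int_0^t\sin s\ud s$ for such $t$,
\[
 M(K)\geq2\sum_i\int_{C_i}z_i\bullet e\ud\HH^2e\geq\sum_i\HH^2(C_i)=4\pi.
 \qedhere
\]
\end{proof}

\begin{remark}
For smooth sets, \ref{lem:crofton} is Crofton's formula. The inequality
\ref{lem:linhart} is due to Linhart \cite{Lin}.
\end{remark}

\section{Sharp lower bounds on the total mean curvature}\label{sec:main}
The preceding results are combined in \ref{thm:main}. The other statements of the
introduction are then deduced from it.

\begin{theorem}\label{thm:main}
Suppose $V$ satisfies the general hypothesis, $S$ is connected, and $K$ is the
convex hull of $S$.

Then
\[
 M(K)\leq M(V),\qquad 2\big(A(V)-A(K)\big)\leq R(K)\big(M(V)-M(K)\big).
\]
\end{theorem}

\begin{proof}
Let $R=R(K)$ and assume $K\subset\B(0,R)$. Given $\eps>0$, choose $F$ as in
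\ref{thm:hull}. Then $H\geq0$ almost everywhere on $\partial F$, and $H=0$ almost
everywhere outside $Z=S_\eps\cap\partial F$. Choose $\theta$ and $E$ as in
\ref{thm:contact}.

By \ref{thm:hull}\,(\ref{it:noholes}), the Euler characteristic of a transversal
plane section of $F$ is the number of its components. Since $S$ is connected,
every plane meeting $K$ also meets $S$, and hence $F$. Therefore
\ref{lem:crofton} and \ref{thm:contact} yield
\begin{equation}\label{eq:first}
 M(K)\leq\int_ZH\ud\HH^2\leq\int\theta|\h|\ud\|V\|+\eps E.
\end{equation}
Letting $\eps\to0+$ proves the first inequality.

For the second, note that $\Per(F)\leq\Per(K_\eps)$, because $F$ is outward
minimising and contained in $K_\eps$. Since $p\bullet\nu(p)=a(p)\bullet\nu(p)+\eps$
and $H\geq0$, it follows from \ref{mr:regular} and \ref{thm:contact} that
\[
 2\Per(K_\eps)\geq2\Per(F)\geq\int_ZH\,a\bullet\nu\ud\HH^2
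 \geq-\int\theta(z)\,\h(z)\bullet z\ud\|V\|z-\eps RE.
\]
On the other hand, testing $\delta V$ with the identity map gives
$2A(V)=-\int\h(z)\bullet z\ud\|V\|z$. Subtracting and using \eqref{eq:first}, one
obtains
\begin{align*}
 2A(V)-2\Per(K_\eps)
 &\leq R\int(1-\theta)|\h|\ud\|V\|+\eps RE\\
 &\leq R\big(M(V)-M(K)\big)+2\eps RE.
\end{align*}
The conclusion follows as $\eps\to0+$.
\end{proof}

\begin{corollary}\label{cor:topping}
Suppose $V$ satisfies the general hypothesis and $S$ is connected.

Then $M(V)>2\pi\diam S$.
\end{corollary}

\begin{proof}
The convex hull $K$ of $S$ contains a segment $I$ of length $\diam S$, and
$M(I)=2\pi\diam S$. As $\HH^2(S)>0$, one has $K\neq I$. The support function of
$K$ is thus at least that of $I$ and not identical to it, so $M(K)>M(I)$. Now
apply \ref{thm:main}.
\end{proof}

\begin{remark}
If $I$ is a segment of length $l$, then $\partial I_r$ has total mean curvature
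$2\pi l+8\pi r$ and diameter $l+2r$. The constant $2\pi$ is therefore optimal.
The same surfaces show that the consequence
$4\pi^2(\diam S)^2<A(V)\int|\h|^2\ud\|V\|$ is optimal. This is the sharp form in
$\R^3$ of the upper diameter bound in Simon \cite{Sim93}.
\end{remark}

\begin{corollary}\label{cor:minkowski}
Suppose $V$ satisfies the general hypothesis.

Then $M(V)^2\geq16\pi A(V)$, with equality if and only if $V$ is a round sphere
of multiplicity one. Moreover, if $S$ is connected and $K$ is its convex hull,
then
\begin{equation}\label{eq:deficit}
 M(V)^2-16\pi A(V)\geq M(K)^2-16\pi A(K)+(M(V)-M(K))^2.
\end{equation}
\end{corollary}

\begin{proof}
Suppose first that $S$ is connected. By \ref{thm:main} and \ref{lem:linhart},
\[
 16\pi\big(A(V)-A(K)\big)\leq8\pi R(K)\big(M(V)-M(K)\big)
 \leq2M(K)\big(M(V)-M(K)\big),
\]
which is \eqref{eq:deficit}.

Let $u=\sum_lu_l$ be the expansion of the support function of $K$ into spherical
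harmonics. The classical formulae $M(K)=2\int u$ and $A(K)=\int(u^2-|\nabla
u|^2/2)$, see \cite{Gro}, give Minkowski's inequality for $K$ in the form
\[
 M(K)^2-16\pi A(K)=8\pi\sum_{l\geq2}\big(l(l+1)-2\big)\int_{\Sph}u_l^2\ud\HH^2\geq0.
\]
Hence $M(V)^2\geq16\pi A(V)$.

If equality holds, then $K$ is a ball and $M(V)=M(K)$, so $A(V)=A(K)$. Every
point of $\partial K$ is an extreme point of $K$ and thus belongs to $S$. By
\ref{mr:varifold}\,(\ref{it:density}), $\|V\|\geq\HH^2\restrict\partial K$. The
two measures have the same mass, so they agree. Conversely, spheres give
equality.

In general, $S$ has finitely many components, at positive distance from each
other. The corresponding parts $V_i$ of $V$ satisfy the general hypothesis, and
\[
 M(V)^2\geq\sum_iM(V_i)^2\geq16\pi\sum_iA(V_i)=16\pi A(V).
\]
The first inequality is strict if there is more than one component.
\end{proof}

\begin{remark}
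The corollary does not extend to integral varifolds whose first variation has a
singular part, if $M(V)$ is replaced by $\|\delta V\|(\R^3)$. A flat disc
satisfies $\|\delta V\|(\R^3)^2=4\pi A(V)$.
\end{remark}

\begin{corollary}\label{cor:boundary}
Suppose $\Sigma$ is a compact connected smooth surface with nonempty boundary,
$f:\Sigma\to\R^3$ is a smooth immersion, $L$ is the length of $f|\partial\Sigma$,
and $K$ is the convex hull of $f[\Sigma]$.

Then
\[
 2\pi\diam f[\Sigma]<M(K)\leq2\int_\Sigma|H|+\pi L.
\]
In particular, $\diam f[\Sigma]<L/2$ if $f$ is minimal.
\end{corollary}

\begin{proof}
For small $r>0$, consider the points $f(x)+ru$, where $u$ is either a unit normal
at $x$, or $x\in\partial\Sigma$ and $u$ lies on the half circle which joins the
two unit normals through the outer conormal. These points form a closed connected
immersed surface of class $C^{1,1}$, whose convex hull contains $K$.

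As $r\to0+$, the parallel part contributes $2\int_\Sigma|H|+O(r)$ to the integral
of $|H|$, and the half tubes contribute $\pi L+O(r)$. The second inequality
follows from \ref{thm:main}. The first follows as in \ref{cor:topping}.
\end{proof}

\begin{remark}
The doubling argument is taken from Miura \cite{Miu22}. Smooth convex plane
domains give equality in the second inequality, and long thin ones show that the
factor $1/2$ is optimal.
\end{remark}

\end{document}
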